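\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\G}{\Gamma}
\newcommand{\bk}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Counting Beyond the Lax--Phillips Exponent]{Counting in Sphere Packings and Hyperbolic Lattices Beyond the Lax--Phillips Exponent}
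\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every lattice acting on hyperbolic $(n+1)$-space with $n\ge22$, and every choice of base points, we improve by a power the Lax--Phillips error term in the lattice point problem. The same holds for geometrically finite groups of critical exponent at least $n-1$, and for the number of spheres of bounded bend in any bounded Kleinian sphere packing. As $n\to\infty$, the new exponent closes half of the gap between the Lax--Phillips exponent and the limit imposed by integral examples. No arithmetic assumption is made. We cut geodesics at their midpoints to obtain an incidence problem on the light cone, and treat that problem by a large values argument and $\ell^2$ decoupling.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to go past the error term that spectral theory gives for sharp counting problems in $\HH^{n+1}$. We treat two such problems together.

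A \emph{Kleinian packing} $\cP$ of $\Sp^n=\partial\HH^{n+1}$ is an infinite family of disjoint open round balls, the complement of whose union is the limit set of a geometrically finite group $\G$; see \cite{KK}. We take $\cP$ to be \emph{bounded}, meaning that $\infty$ lies inside one of the balls. Writing $b(S)$ for the bend (signed inverse radius) of a sphere, the first problem is to estimate
\[
N_\cP(T):=\#\{S\in\cP:b(S)<T\}.
\]
The second is the classical orbit problem. Given a geometrically finite group $\G$ and points $z,w\in\HH^{n+1}$, estimate
\[
N_\G(T):=\#\{\gamma\in\G:\cosh\dist(z,\gamma w)<T\}.
\]

Let $\delta$ be the critical exponent of $\G$. It equals $n$ for a lattice, and lies between $n-1$ and $n$ for a packing. We assume throughout that $\delta\ge n-1$. Below $n^2/4$, the spectrum of the Laplacian $\Delta\ge0$ on $L^2(\G\bk\HH^{n+1})$ consists of finitely many eigenvalues $s_j(n-s_j)$, where
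\[
\delta=s_0>s_1\ge\dots\ge s_k>n/2;
\]
see \cite{LP,Sul}. We say that a counting function $N$ has \emph{saving} $\eta$ if there are constants $c_j$ such that, for every $\eps>0$,
\begin{equation}\label{eq:saving}
N(T)=\sum_{j}c_jT^{s_j}+O(T^{\delta-\eta+\eps}).
\end{equation}

In 1982, Lax and Phillips \cite{LP} showed that $N_\G$ has saving
\begin{equation}\label{eq:LP}
\eta_{LP}=\frac{2}{n+2}\Big(\delta-\frac n2\Big).
\end{equation}
For lattices with $n=1$ this is Selberg's error term $T^{2/3}$. More is known for special arithmetic groups and base points, or after averaging; see \cite{CD} for recent work on cocompact groups, which includes bounds for almost all base points. We know of no improvement of \eqref{eq:LP}, for any $n\ge2$, that holds for all lattices and all base points.

For packings, the asymptotic formula for the Apollonian count is due to Kontorovich--Oh \cite{KO}, and power savings to Vinogradov \cite{Vin} and Lee--Oh \cite{LO}. In general dimension, Kontorovich--Lutsko \cite{KL} obtained one main term with saving $\frac2{n+3}(\delta-s_1)$, where $s_1$ is read as $n/2$ if $k=0$, under a hypothesis on nonspherical complementary series. Edwards \cite{Edw} has recently reached \eqref{eq:LP} for circle packings.

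\begin{theorem}\label{thm:pack}
Let $n\ge22$, and let $\cP$ be a bounded Kleinian packing of $\Sp^n$. Then $N_\cP$ has saving
\begin{equation}\label{eq:eta}
\eta=\frac1{n+1}\Big(\delta-\frac{20+8(n-\delta)}{n}\Big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:orbit}
Let $n\ge22$, and let $\G$ be a geometrically finite group of isometries of $\HH^{n+1}$ with $\delta\ge n-1$. Then $N_\G$ has the saving \eqref{eq:eta}, for all $z,w\in\HH^{n+1}$. In particular, for every lattice, cocompact or not,
\[
N_\G(T)=\sum_jc_jT^{s_j}+O\big(T^{\,n-1+\frac{n+20}{n(n+1)}+\eps}\big).
\]
\end{theorem}

For lattices, $\eta=\frac{n^2-20}{n(n+1)}$ exceeds $\eta_{LP}=\frac n{n+2}$ exactly when $n\ge22$. As $\delta$ decreases, $\eta_{LP}$ falls faster than $\eta$. Hence $\eta>\eta_{LP}$ in every case covered by the theorems.

No general theorem can have a saving greater than $1$. Indeed, if all the bends, or all the numbers $\cosh\dist(z,\gamma w)$, are integers, then $N(T)$ has jumps of size $\gg T^{\delta-1}$. The distances to this limit are
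\[
1-\eta_{LP}=\frac{2(n+1-\delta)}{n+2},\qquad 1-\eta=\frac{n+1-\delta}{n+1}+O(n^{-2}).
\]
So for large $n$ the gap is halved.

\begin{remark}
Nonarithmetic lattices \cite{GPS} and Kleinian packings \cite{KK} exist in every dimension. The theorems need no hypothesis on complementary series, and \eqref{eq:eta} does not involve the spectral gap. The constant $c_0$ is the positive constant in the known leading asymptotics \cite{LP,Kim}.
\end{remark}

\begin{remark}
The bound $n\ge22$ has not been optimized, but the method does need large dimension. It says nothing about Fuchsian groups or the Apollonian gasket, and it does not reach the saving $1$.
\end{remark}

\subsection{Ideas in the Proof}\

\textbf{Previous Approach:} Smoothing the cutoff at relative scale $1/H$ changes the count by $T^\delta/H$. If absolute values are put inside the spectral expansion, the smoothed count has error $T^{n/2}H^{n/2}$. Balancing the two gives \eqref{eq:LP}. To do better one must find cancellation among the frequencies $t\asymp H$ in a sum such as $\sum_j\phi_j(z)\phi_j(w)T^{it_j}$, and a general group offers no evident source for it.

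\textbf{New Ideas:} We use spectral theory only for frequencies up to $T^{1/4}$. For the rest, we view each geodesic from its midpoint. After rescaling, its ends become vectors $p$ and $\ell$ near the light cone in $\R^{n+2}$, and the counting condition becomes $\ip p\ell<1$. Here $p$ and $\ell$ range independently over sets $P$ and $L$ of size about $M=T^{\delta/2}$. All we use about these sets is their size, and that their directions are $T^{-1/2}$-separated.

This is an incidence problem at resolution $1/H$. For lattices, the Lax--Phillips exponent corresponds to the condition $M^2\ge H^{n+2}$, which is Falconer's threshold \cite{Fal} in $\R^{n+1}$. For translates of a paraboloid that threshold is attained by grids \cite{IS}, so an improvement has to use our particular geometry. We lower it to $M^2\ge H^{n+1+O(1/n)}$.

In outline, suppose that $u(\xi)=\sum_pe(p\cdot\xi)$ has size $\lambda M$ along the rays $\{\theta\ell:\theta\asymp H\}$. By the Hal\'asz--Montgomery argument \cite{Mon}, $|u|$ then has mean at least $\lambda^2M$ on differences of rays. We bound this mean by the $L^2$ mass of the large values of $u$ and the additive energy of the rays. Energy plays a similar role in the large values estimates of Heath-Brown \cite{HB} and Guth--Maynard \cite{GM}. Because the cone is curved, decoupling \cite{BD} gains a factor $H$ over Plancherel in each of the two quantities. For the energy we must also control spheres passing near unusually many directions of $L$, and we do so by a high--low argument in the manner of Guth--Solomon--Wang \cite{GSW}. Up to factors $T^{O(1/n)}$, the outcome is $\lambda^2\ll H^{(n-3)/2}/M$. What we need is $\lambda\le1/H$.

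\textbf{In the Kleinian Setting:} The geodesics now join $\infty$ to the hyperplanes bounded by the spheres. Separation of directions comes from the disjointness of the balls. The low frequencies are handled by extending to all dimensions a resolvent argument of Edwards \cite{Edw}.

\subsection{Organization}
Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:cone} proves the estimate on the light cone, in which no group appears. Section \ref{sec:geom} puts the two counting problems in a common form, and Section \ref{sec:count} proves the theorems.

\section{Preliminaries}\label{sec:prelim}

We write $e(x)=e^{2\pi ix}$. The notation $A\lessapprox B$ means that $A\ll_\eps T^\eps B$ for every $\eps>0$, and $T$ is always large. Implied constants may depend on $n$, on the group and base points or packing, and on constants called $C$.

\subsection{Hyperbolic space}
Give $\R^{n+2}$ the form $\ip xy=x_0y_0-x'\cdot y'$, where $x=(x_0,x')$. Then
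\[
\HH:=\HH^{n+1}=\{o:\ip oo=1,\ o_0>0\},\qquad \cosh\dist(o,o')=\ip o{o'}.
\]
Since $\G$ is geometrically finite, every bounded neighborhood of its convex core has finite volume \cite{Bow}.

The spectrum of $\Delta$ lies in $[\delta(n-\delta),\infty)$, and the corresponding spherical functions are $O(e^{(\delta-n)r})$ at radius $r$. So the operator $\mathcal A_R$ of integration over balls of radius $R$ satisfies
\begin{equation}\label{eq:ball}
\|\mathcal A_R\|_{L^2(\G\bk\HH)\to L^2(\G\bk\HH)}\ll e^{\delta R}.
\end{equation}

\subsection{Band-limited functions}
For a finite complex measure $\alpha$ on $\R^{n+2}$, let $\|\alpha\|$ be its total variation, and put $\check\alpha(x)=\int e(x\cdot\xi)\,d\alpha(\xi)$. Fix a Schwartz function $W$ with $|W|\ge1$ on a sufficiently large ball about $0$, and with $\widehat W$ supported in the unit ball. Plancherel and Cauchy--Schwarz give the large sieve inequality
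\begin{equation}\label{eq:LS}
\int|W(R(x-y))\,\check\alpha(x)|^2dx\ll R^{-(n+2)}\,\|\alpha\|\,\sup_\xi|\alpha|(B(\xi,R)),
\end{equation}
for all $R>0$ and $y\in\R^{n+2}$. If $\widehat F$ is supported in $B(0,CR)$, and $Q$ runs over a grid of cubes of side $1/R$, then the Plancherel--P\'olya inequality states that
\begin{equation}\label{eq:PP}
\sum_Q\sup_Q|F|^2\ll R^{n+2}\int|F|^2.
\end{equation}

\subsection{Decoupling}
Partition $\Sp^n$ into $O(H^{n/2})$ caps $\tau$ of diameter $\asymp H^{-1/2}$, and put $q=2+4/n$.

\begin{theorem}[Bourgain--Demeter {\cite[Theorem 1.2]{BD}}]
Let $F=\sum_\tau F_\tau$, where $\widehat{F_\tau}$ is supported within $C/H$ of $\{r(1,x):x\in\tau,\ C^{-1}\le r\le C\}$. Then
\[
\|F\|_q\ll_\eps H^\eps\Big(\sum_\tau\|F_\tau\|_q^2\Big)^{1/2}.
\]
\end{theorem}

Since $(H^{n/2})^{q/2-1}=H$, H\"older's inequality gives the form that we use:
\begin{equation}\label{eq:dec}
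\int|F|^{q}\ll_\eps H^{1+\eps}\sum_\tau\|F_\tau\|_\infty^{4/n}\int|F_\tau|^2.
\end{equation}

\section{A Bilinear Estimate on the Light Cone}\label{sec:cone}

Fix $C\ge1$. Call a finite set $P\subset\R^{n+2}$ \emph{$T$-sparse} if:
\begin{enumerate}
\item each $p\in P$ has $C^{-1}\le p_0\le C$ and $\big||p'|-p_0\big|\le C/T$;
\item each cap of radius $T^{-1/2}$ in $\Sp^n$ contains the direction $p'/|p'|$ of at most $C$ points of $P$.
\end{enumerate}
Put $X=T^{n/2}$. A cap of radius $r$ then contains the directions of $O(1+Xr^n)$ points of $P$.

\begin{theorem}\label{thm:cone}
Let $n\ge22$ and $T^{(n-1)/2}\le M\le X$, and put $D=X/M$. Let $P,L$ be $T$-sparse sets with at most $CM$ elements each, and let $|a_p|,|b_\ell|\le1$. Suppose that
\begin{equation}\label{eq:H1}
H_1^{\,n+1}\,T^{20/n}D^{16/n}\le M^2.
\end{equation}
Then for $T^{1/4}\le H\le H_1$,
\[
\cE:=\frac1H\int_H^{2H}\Big|\sum_{p\in P}\sum_{\ell\in L}a_pb_\ell\,e(\theta\,p\cdot\ell)\Big|\,d\theta\ \lessapprox\ \frac{M^2}{H_1}.
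\]
\end{theorem}

Note that $1\le D\le T^{1/2}$ and $H_1\le T$. For $\Theta\ge1$, define a measure on the rays through $L$ by
\[
\nu_\Theta=\sum_{\ell\in L}\int_{\Theta/2\le|\theta|\le3\Theta}\delta_{\theta\ell}\,d\theta,
\]
where $\delta_\xi$ is the unit mass at $\xi$. The rays that meet a ball of radius $R\ll\Theta$ have directions in $O(1)$ caps of radius $R/\Theta$. Thus
\begin{equation}\label{eq:rays}
\|\nu_\Theta\|\ll\Theta M,\qquad \nu_\Theta(B(\xi,R))\ll R\big(1+X(R/\Theta)^n\big).
\end{equation}
Choose a function $c(\theta)$ of modulus one that removes the absolute value in $\cE$, and put $\alpha=\sum_\ell b_\ell\int_H^{2H}c(\theta)\delta_{\theta\ell}\,d\theta$. Then $H\cE=\sum_pa_p\check\alpha(p)$, and so
\begin{equation}\label{eq:CS}
(H\cE)^2\ll M\sum_{p\in P}|\check\alpha(p)|^2.
\end{equation}

\subsection{Frequencies below $T^{3/4}$}
A cube of side $1/H$ contains $O(1+XH^{-n})$ points of $P$. Apply \eqref{eq:PP} to $W\check\alpha$, and then \eqref{eq:LS} and \eqref{eq:rays} with $R=1$. This gives
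\[
\sum_p|\check\alpha(p)|^2\ll(1+XH^{-n})^2H^{n+3}M.
\]
If $T^{1/4}\le H\le T^{3/4}$, it follows that
\[
\cE\ll MH^{(n+1)/2}(1+XH^{-n})\ll MT^{3(n+1)/8}\le M^2/T,
\]
which suffices. For the rest of this section we assume that $T^{3/4}\le H\le T$. Then $XH^{-n}\le1$, and each cap $\tau$ of diameter $\asymp H^{-1/2}$ carries $O(XH^{-n/2})$ points of $P$ or of $L$.

\subsection{Large values}
Let $u(\xi)=\sum_{p\in P}e(p\cdot\xi)$.

\begin{lemma}\label{lem:large}
Let $\mu\ge T^{-2}$, and let $E$ be the set of $\xi$ with $|\xi|\ll H$ and $|u(\xi)|>\mu M$. Then
\[
\int_E|u|^2\lessapprox H^{n+1}M\,(T^2D)^{4/n}.
\]
\end{lemma}

\begin{proof}
Split $u=\sum u_\tau$ according to the direction of $p$, and let $F_\tau(\xi)=W(\xi/H)u_\tau(\xi)$. We have $\|F_\tau\|_\infty\ll XH^{-n/2}$. By \eqref{eq:LS} with $R=1/H$, we also have $\sum_\tau\int|F_\tau|^2\ll H^{n+2}M$. So \eqref{eq:dec} gives
\[
\int_{|\xi|\ll H}|u|^{2+4/n}\lessapprox H\cdot X^{4/n}H^{-2}\cdot H^{n+2}M=H^{n+1}MX^{4/n}.
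\]
Now divide by $(\mu M)^{4/n}$.
\end{proof}

\subsection{The energy of the rays}
Fix a Schwartz function $\psi$ on $\R$ such that $0\le\widehat\psi\le1$, $\widehat\psi=1$ on $[1,2]$, and $\widehat\psi$ is supported in $[1/2,3]$. Put
\[
\nu=\sum_{\ell\in L}\int\widehat\psi(\theta/H)\,\delta_{\theta\ell}\,d\theta,\qquad
f(x)=\frac1H\check\nu(x)=\sum_{\ell\in L}\psi(Hx\cdot\ell).
\]
Then $|\alpha|\le\nu\le\nu_H$. The function $f$ is a signed count of the points of $L$ within about $1/H$ of the hyperplane $x^\perp$, and $M/H$ is the natural size of the unsigned count.

\begin{proposition}\label{prop:energy}
We have
\[
\int_{|x|\le1}|f|^4\lessapprox\frac{M^3}{H^4}\,(TD)^{12/n}.
\]
\end{proposition}

\begin{proof}
Let $\kappa_0=(TD)^{1/n}$. We split the integral according to the size of $f$.

\textbf{Moderate values:} Write $f=\sum f_\tau$ according to the direction of $\ell$. Then $\|f_\tau\|_\infty\ll XH^{-n/2}$. By \eqref{eq:LS} and \eqref{eq:rays} with $R=1$, we have $\sum_\tau\int|Wf_\tau|^2\ll M/H$. Apply \eqref{eq:dec} to the functions $(Wf_\tau)(x/H)$, and rescale, to get
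\[
\int_{|x|\le1}|f|^{2+4/n}\lessapprox MX^{4/n}H^{-2}.
\]
Therefore the set where $|f|\le\kappa_0^4M/H$ contributes
\[
\lessapprox\Big(\frac{\kappa_0^4M}H\Big)^{2-4/n}\frac{MX^{4/n}}{H^2}
\le\frac{M^3}{H^4}\,\kappa_0^8\,(HD)^{4/n}\le\frac{M^3}{H^4}\,\kappa_0^{12}.
\]
This is the bound claimed.

\textbf{Large values:} For $\kappa=2^j\kappa_0$ with $j\ge0$, let
\[
E_\kappa=\{x:|x|\le1,\ \ \kappa^4M/H<|f(x)|\le16\kappa^4M/H\}.
\]
Since $f\ll M$, only $O(\log T)$ values of $\kappa$ occur, all with $\kappa^4\ll H$. We use positivity to show that $E_\kappa$ is visible at a much lower frequency.

Fix a Schwartz function $\phi\ge0$, with $\phi\ge1$ on $[-1,1]$ and with $\widehat\phi$ supported in $[-1,1]$. Set
\[
g(x)=\frac H{\kappa^3}\sum_{\ell}\phi\Big(\frac{Hx\cdot\ell}{\kappa^3}\Big)
=\int\widehat\phi\Big(\frac{\kappa^3\theta}H\Big)\sum_\ell e(\theta\,x\cdot\ell)\,d\theta.
\]
As $\kappa\ge T^{1/n}$, the terms of $f(x)$ with $|x\cdot\ell|>\kappa^3/H$ add up to $O(M/T^2)$. So for $x\in E_\kappa$ there are $\gg\kappa^4M/H$ points $\ell$ with $|x\cdot\ell|\le\kappa^3/H$. Hence $g(x)\gg\kappa M$ on $E_\kappa$.

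Use a smooth partition of unity in $\theta$ to write $g=\sum g_\Theta$, over powers of two with $1\le\Theta\ll H/\kappa^3$. The piece $g_1$ comes from $|\theta|\le2$, and each other $g_\Theta$ from $\Theta/2\le|\theta|\le2\Theta$. For each $x\in E_\kappa$ there is a $\Theta$ with
\begin{equation}\label{eq:gbig}
|g_\Theta(x)|\gg\kappa M/\log T.
\end{equation}
Trivially $g_\Theta\ll\Theta M$, so this $\Theta$ satisfies
\begin{equation}\label{eq:range}
\kappa/\log T\ll\Theta\ll H/\kappa^3.
\end{equation}

Fix such a $\Theta$. Let $\mathcal Q$ be the set of cubes, in a grid of side $1/\Theta$, that contain a point $|x|\le1$ satisfying \eqref{eq:gbig}. By \eqref{eq:LS} and \eqref{eq:rays},
\[
\int|Wg_\Theta|^2\ll\Theta M(1+X\Theta^{-n}).
\]
So \eqref{eq:PP} bounds the total volume of these cubes:
\[
\sum_{Q\in\mathcal Q}|Q|\lessapprox\frac{\Theta\,(1+X\Theta^{-n})}{\kappa^2M}.
\]
On any one cube $Q$, apply \eqref{eq:LS} to $\nu/H$ with $R=\Theta$. With \eqref{eq:rays}, this gives
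\[
\frac1{|Q|}\int_Q|f|^2\ll\frac{M\Theta}{H}\big(1+X(\Theta/H)^n\big).
\]
Multiply the last two bounds together, and then by $(\kappa^4M/H)^2$. Using \eqref{eq:range}, we find that the part of $E_\kappa$ covered by $\mathcal Q$ contributes to $\int|f|^4$ an amount
\begin{align*}
&\lessapprox\frac{M^2\kappa^6}{H^3}\Big(\Theta^2+X\Theta^{2-n}+\frac{X\Theta^{n+2}}{H^n}+\frac{X^2\Theta^2}{H^n}\Big)\\
&\lessapprox\frac{M^3}{H^4}\Big(\frac{DH^3}X+DH\kappa^{8-n}+DH^3\kappa^{-3n}+DXH^{3-n}\Big).
\end{align*}
Recall that $T^{3/4}\le H\le T$, $D\le T^{1/2}$ and $\kappa^n\ge\kappa_0^n=TD$. The four terms in the last bracket are therefore at most
\[
T^{(7-n)/2},\qquad\kappa_0^8,\qquad1,\qquad T^{(11-n)/4},
\]
respectively. Each is at most $\kappa_0^{12}$. Summing over $\Theta$ and $\kappa$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}
Opening the square in \eqref{eq:CS}, and using $|\alpha|\le\nu$, gives
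\[
(H\cE)^2\ll M\iint|u(\xi-\xi')|\,d\nu(\xi)\,d\nu(\xi').
\]
Let $\varphi$ be the convolution of $(1+|\xi|)^{-10n}$ with a nonzero, nonnegative, even Schwartz function whose Fourier transform is supported in the unit ball. Then $\varphi(\xi)\asymp(1+|\xi|)^{-10n}$. The frequencies of $u$ are bounded, so $u$ is its own convolution with a fixed Schwartz function. Hence $|u|\ll|u|*\varphi$, and
\[
(H\cE)^2\ll M\int|u(\xi)|\,m(\xi)\,d\xi,\qquad m:=\nu*\tilde\nu*\varphi,
\]
where $\tilde\nu$ is the reflection of $\nu$ in the origin.

We have $\int m\ll(HM)^2$. By Plancherel and Proposition \ref{prop:energy},
\[
\int m^2\ll H^4\int_{|x|\le1}|f|^4\lessapprox M^3(TD)^{12/n}.
\]
Outside a ball of radius $O(H)$, the mass of $m$ is $O(T^{-2}(HM)^2)$.

Take $\mu=H_1^{-2}$. Where $|u|\le\mu M$, and outside that ball, we estimate trivially. On the remaining set we use Cauchy--Schwarz and Lemma \ref{lem:large}. The result is
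\[
\int|u|\,m\lessapprox\mu M(HM)^2+\big(H^{n+1}M(T^2D)^{4/n}\big)^{1/2}\big(M^3(TD)^{12/n}\big)^{1/2}.
\]
Therefore
\[
\cE^2\lessapprox\frac{M^4}{H_1^2}+M^3H^{(n-3)/2}\,T^{10/n}D^{8/n}.
\]
Since $H\le H_1$, condition \eqref{eq:H1} shows that the second term is at most the first. \qed

\section{Orbits and Kleinian Sphere Packings}\label{sec:geom}

\subsection{A common description}
Both problems count the elements $w$ of a $\G$-invariant set $\cW\subset\R^{n+2}$ according to the size of
\[
b(w):=\ip vw,
\]
where $v$ is a fixed vector with finite stabilizer $\G_v$.

In the \emph{orbit case}, $v$ is the first base point and $\cW$ is the orbit of the second. The count differs from $N_\G$ only by a constant factor, the order of a finite stabilizer.

In the \emph{packing case} we use inversive coordinates. The ball of center $c$ and radius $r$ corresponds to a vector $w$ with $\ip ww=-1$, and $\infty$ to a null vector $v$. For $o=(x,y)$ in the upper half-space,
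\begin{equation}\label{eq:coords}
\ip vw=\frac1r,\qquad\ip vo=\frac1y,\qquad\ip wo=\frac{|x-c|^2+y^2-r^2}{2ry}.
\end{equation}
We let $\cW$ be the set of balls of $\cP$. The hyperplane $\Pi_w$ bounded by the sphere $w$ satisfies $|\ip wo|=\sinh\dist(o,\Pi_w)$. By the Structure Theorem of Kapovich--Kontorovich \cite{KK}, $\cW$ consists of finitely many $\G$-orbits, and each $\G_w\bk\Pi_w$ has finite volume. The one sphere of negative bend will be ignored.

In either case there is a $c>0$ such that any two distinct elements $x,y$ of $\G v$, or of $\cW$, satisfy
\begin{equation}\label{eq:sep}
\ip xy\ge\ip xx+c.
\end{equation}
For an orbit of points, this is discreteness. For disjoint balls, $\ip xy\ge1$. Finally, $\infty$ lies in the domain of discontinuity, so some horoball at $\infty$ is disjoint from its translates by elements outside $\G_v$. This gives \eqref{eq:sep} for the null vectors.

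It follows from \eqref{eq:sep} that only $O(1)$ of the orbit points, or of the hyperplanes $\Pi_w$, come within bounded distance of any given point of $\HH$.

\subsection{The view from a midpoint}
For $o\in\HH$, let $P_o$ be the set of $p\in T^{-1/2}\G v$ with $\frac1{10}\le\ip po\le3$. Define $L_o\subset T^{-1/2}\cW$ in the same way. Let $\cC\subset\G\bk\HH$ be any fixed bounded neighborhood of the convex core.

\begin{lemma}\label{lem:sparse}
After an isometry taking $o$ to $(1,0,\dots,0)$, the sets $P_o$ and $L_o$ are $T$-sparse, with a constant independent of $o$. Moreover,
\begin{equation}\label{eq:card}
\int_\cC\big(|P_o|^2+|L_o|^2\big)\,do\ll T^\delta.
\end{equation}
\end{lemma}

\begin{proof}
Condition (1) holds because $|\ip pp|\le1/T$. For (2), let $x,y$ be two of the vectors before rescaling, so that $x_0,y_0\asymp T^{1/2}$ and $\ip xx=\ip yy\in\{0,\pm1\}$. If their directions make an angle $\vartheta$, then
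\[
\ip xy=\frac{\ip xx}2\Big(\frac{x_0}{y_0}+\frac{y_0}{x_0}\Big)+O\big(T\vartheta^2+T^{-1}\big).
\]
By \eqref{eq:sep}, the numbers $T^{1/2}\vartheta$ and $|x_0/y_0-1|$ cannot both be smaller than a suitable constant. This gives (2).

For \eqref{eq:card}, consider first a set of points or of hyperplanes. Let $\beta$ be the sum of the indicator functions of their unit neighborhoods. It is bounded and integrable on $\G\bk\HH$, so it lies in $L^2$. The cardinality in question is $O(\mathcal A_R\beta(o))$ with $R=\frac12\log T+O(1)$, and \eqref{eq:ball} applies.

It remains to treat $P_o$ when $v$ is null. All lifts of points of $\cC$ lie in a bounded Euclidean region of the upper half-space. If $\ip{\gamma v}o\asymp T^{1/2}$, then $\gamma^{-1}o$ has height $\asymp T^{-1/2}$. So it lies within $\frac12\log T+O(1)$ of a fixed point of $\HH$, and we are back in the case of an orbit of points.
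\end{proof}

\subsection{The Dirichlet series}
Let $Z(s)=\sum b(w)^{-s}$, summed over $w\in\cW$ with $b(w)>0$. It converges for $\re s>n$. We need only a crude bound on its continuation. The proof in the orbit case is classical. In the packing case we follow Edwards \cite{Edw}, who treated $n=2$.

\begin{proposition}\label{prop:Z}
The function $Z$ continues meromorphically to $\re s>n/2$. It has finitely many poles there, all real. Those to the right of $\delta-1$ are simple and lie among the $s_j$. For $\frac{n+1}2\le\re s\le n+1$ and $|\im s|\ge1$, we have $Z(s)\ll|s|^n$.
\end{proposition}

\begin{proof}
Write $\lambda_s=s(n-s)$. The resolvent $(\Delta-\lambda_s)^{-1}$ on $L^2(\G\bk\HH)$ is meromorphic for $\re s>n/2$, with simple poles at the $s_j$. In the stated region $|\im\lambda_s|\gg|s|$. By the spectral theorem, the resolvent therefore has norm $O(|s|^{-1})$ on $L^2$, and norm $O(1)$ from $L^2$ to the Sobolev space $H^1$.

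\textbf{Orbit case:} Let $F_s(o)=\sum_w\ip ow^{-s}$, so that $Z(s)=F_s(v)$. For $\re s>n$, this function is bounded and integrable on $\G\bk\HH$, hence in $L^2$. Differentiation gives
\[
(\Delta-\lambda_s)F_s=s(s+1)F_{s+2}.
\]
This recursion continues $F_s$ to $\re s>n/2$, with poles only at points $s_j-2i$, $i\ge0$. The poles to the right of $\delta-2$ are simple.

Each step of the recursion costs a factor $O(|s|)$, and at most $n/4+1$ steps are needed. So $\|F_s\|_2\ll|s|^{n/4+1}$. By elliptic regularity, $|F_s(v)|\ll\sum_{i\le(n+5)/4}\|\Delta^iF_s\|_2$. By the recursion again, this is $\ll|s|^{3n/4+7/2}\ll|s|^n$.

\textbf{Packing case:} Work in the upper half-space, with Euclidean norm $|o|$. Choose $R$ so large that $\{|o|\ge R\}$ misses every $\Pi_w$, and misses its own translates by elements outside $\G_v$. Let $\chi$ be a smooth function of $|o|$, equal to $1$ for $|o|\le R$ and to $0$ for $|o|\ge2R$. Let $F_s$ and $J_s$ be the sums over $\G$ of the translates of $\chi y^s$ and of $(\Delta-\lambda_s)(\chi y^s)$, respectively.

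Since $\Delta y^s=\lambda_sy^s$, the function $(\Delta-\lambda_s)(\chi y^s)$ is supported in $R\le|o|\le2R$, where it is $O(|s|y^{\re s+1})$. So $J_s$ is holomorphic with values in $L^2(\G\bk\HH)$ for $\re s>n/2$, and $\|J_s\|_2\ll|s|$ in the stated region. For $\re s>n$, the resolvents on $\HH$ and on $\G\bk\HH$ are given by convolution with the same integrable radial kernel. Hence $F_s=(\Delta-\lambda_s)^{-1}J_s$.

Let $\Per(F)$ be the sum of the integrals of $F$ over $\G_w\bk\Pi_w$, for $w\in\G\bk\cW$. These hypersurfaces have finite volume, and the unit neighborhoods of the $\Pi_w$ overlap boundedly. So the trace inequality shows that $\Per$ is bounded on $H^1$. Unfolding, we get for $\re s>n$
\[
\Per\big((\Delta-\lambda_s)^{-1}J_s\big)=\sum_{w\in\cW}\int_{\Pi_w}y^s=c(s)\big(Z(s)+r_0^s\big).
\]
Here $r_0$ is the radius of the outer sphere, and
\[
c(s)=\int_{|x|<1}(1-|x|^2)^{(s-n-1)/2}dx=\pi^{n/2}\,\frac{\Gamma(\frac{s-n+1}2)}{\Gamma(\frac{s+1}2)},
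\]
with Euler's gamma function on the right. The function $1/c(s)$ is holomorphic for $\re s>0$, and is $O(|s|^{n/2})$ in the stated region. This continues $Z$, with $Z(s)\ll|s|^{n/2+1}$.
\end{proof}

Define $c_j$ so that the polar part of $Z$ to the right of $\delta-1$ is $\sum_jc_js_j/(s-s_j)$, with $c_j=0$ for $s_j\le\delta-1$. For a test function $\Psi$, put
\[
\mathcal M(\Psi)=\sum_jc_js_jT^{s_j}\int_0^\infty\Psi(x)x^{s_j-1}dx.
\]
Apply Mellin inversion, and move the contour to a line free of poles between $\frac{n+1}2$ and $\frac n2+1$. For smooth $\Psi$ supported in $[1/8,4]$, this gives
\begin{equation}\label{eq:low}
\sum_{w\in\cW}\Psi\Big(\frac{b(w)}T\Big)=\mathcal M(\Psi)+O\Big(T^{\delta-1+\eps}\|\Psi\|_\infty+T^{n/2+1}\|\Psi\|_{C^{n+2}}\Big).
\end{equation}

\section{Counting}\label{sec:count}

Let $\eta$ be given by \eqref{eq:eta}, so that $3/4<\eta<1$. Put
\[
H_0=T^{1/4},\qquad H_1=T^\eta.
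\]
Then \eqref{eq:H1} holds with equality for $M=T^{\delta/2}$, and so it holds for all $T^{\delta/2}\le M\le X$.

Fix a small $\eps>0$. Let $\Psi:\R\to[0,1]$ be smooth, and equal to the indicator function of $[1/2,1)$ outside the $T^\eps/H_1$-neighborhoods of the two endpoints. Assume that $\Psi^{(j)}\ll_j(H_1T^{-\eps})^j$ for all $j$.

\begin{theorem}\label{thm:smooth}
For every such $\Psi$,
\[
\sum_{w\in\cW}\Psi\Big(\frac{b(w)}T\Big)=\mathcal M(\Psi)+O(T^{\delta-\eta+\eps}).
\]
\end{theorem}

\subsection{Proof of Theorems \ref{thm:pack} and \ref{thm:orbit}}
Apply Theorem \ref{thm:smooth} to a majorant and a minorant of the indicator function of $[1/2,1)$. Replacing $\Psi$ by that indicator changes $\mathcal M(\Psi)$ by $O(T^{\delta+\eps}/H_1)$. Hence
\[
\#\{w:T/2\le b(w)<T\}=\sum_jc_j\big(T^{s_j}-(T/2)^{s_j}\big)+O(T^{\delta-\eta+\eps}).
\]
Summing this over $T,T/2,T/4,\dots$ gives \eqref{eq:saving}. \qed

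\subsection{Proof of Theorem \ref{thm:smooth}}\

\textbf{Removing the Low Frequencies:} Write $\Psi=\Psi^\flat+\Psi^\sharp$, where $\widehat{\Psi^\flat}$ is the product of $\widehat\Psi$ with a smooth cutoff equal to $1$ on $[-2H_0,2H_0]$ and supported in $[-4H_0,4H_0]$. Fix a smooth function $\chi$, supported in $[1/8,4]$ and equal to $1$ on $[1/4,2]$. Then $\Psi=\chi\Psi^\flat+\chi\Psi^\sharp$.

We have $\|\chi\Psi^\flat\|_{C^j}\ll H_0^j$, and
\[
T^{n/2+1}H_0^{n+2}=T^{(3n+6)/4}\le T^{\delta-1}.
\]
Also $\mathcal M(\chi\Psi^\sharp)\ll1$, since $\Psi^\sharp$ has no frequencies below $2H_0$ and $\chi(x)x^{s_j-1}$ is a fixed smooth function. By \eqref{eq:low}, it therefore remains to show that
\begin{equation}\label{eq:goal}
\Sigma:=\sum_{w\in\cW}(\chi\Psi^\sharp)\Big(\frac{b(w)}T\Big)\lessapprox\frac{T^\delta}{H_1}.
\end{equation}

\textbf{Cutting at the Midpoint:} Fix a smooth function $\omega:\R\to[0,1]$, supported in $[1/10,3]$ and equal to $1$ on $[1/8,2]$. For $w\in\cW$, put $p=T^{-1/2}v$ and $\ell=T^{-1/2}w$. Suppose that $t:=\ip p\ell=b(w)/T$ lies in $[1/8,4]$, and define
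\[
I(t)=\int_\HH\omega(\ip po)\,\omega(\ip\ell o)\,do.
\]
The vector $p+\ell$ is timelike. Let $o_*\in\HH$ be its normalization. Then $\ip p{o_*}$ and $\ip\ell{o_*}$ both equal $\sqrt{t/2}+O(1/T)$. Consequently the integrand is $1$ on a ball of fixed radius about $o_*$, and it vanishes unless $\ip{o_*}o\ll1$.

Move $o_*$ to $(1,0,\dots,0)$, and rotate $p$ and $\ell$ into the $(x_0,x_1)$-plane. Their coordinates are then smooth functions of $(t,1/T)$. So $I$ depends only on $t$ and $T$, it satisfies $I\asymp1$, and its derivatives in $t$ are bounded uniformly in $T$.

The point $o_*$ is within bounded distance of the convex hull of the limit set. In the orbit case, it is the midpoint of the segment from $v$ to $w$, and both endpoints are within bounded distance of the hull. In the packing case, \eqref{eq:coords} shows that it has height $\asymp T^{-1/2}$, and lies horizontally within $O(T^{-1/2})$ of the sphere $w$, which is contained in the limit set.

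Put $\Phi=\chi\Psi^\sharp/I$. Insert the integral defining $I$ into \eqref{eq:goal}, and fold it onto $\G\bk\HH$. For a suitable bounded neighborhood $\cC$ of the convex core, we obtain
\begin{equation}\label{eq:fold}
\Sigma=|\G_v|\int_\cC\ \sum_{p\in P_o}\sum_{\ell\in L_o}\omega(\ip po)\,\omega(\ip\ell o)\,\Phi(\ip p\ell)\ do.
\end{equation}

\textbf{Applying the Bilinear Estimate:} The function $\widehat{\Psi^\sharp}$ vanishes on $[-2H_0,2H_0]$, is $O(1/|\theta|)$, and decays rapidly beyond $H_1T^{-\eps}$. The function $\chi/I$ has uniformly bounded derivatives. Hence $\widehat\Phi(\theta)\ll1/|\theta|$, and the integral of $|\widehat\Phi|$ outside the range $H_0\le|\theta|\le H_1$ is $O(T^{-A})$ for every $A$.

Fix $o$, and move it to $(1,0,\dots,0)$. Then $\ip p\ell=p\cdot(\ell_0,-\ell')$, and by Lemma \ref{lem:sparse} both sets of vectors are $T$-sparse. Let
\[
M_o=\min\big\{X,\ \max(T^{\delta/2},|P_o|,|L_o|)\big\}.
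\]
Sparse sets have $O(X)$ elements, so $|P_o|,|L_o|\ll M_o$. Expand $\Phi$ by Fourier inversion, and split the range $H_0\le|\theta|\le H_1$ dyadically. Theorem \ref{thm:cone}, with $M=M_o$, applies to each piece; negative $\theta$ are handled by conjugation. The integrand in \eqref{eq:fold} is thus $\lessapprox M_o^2/H_1$, uniformly in $o$.

Finally, $\cC$ has finite volume, so \eqref{eq:card} gives $\int_\cC M_o^2\,do\ll T^\delta$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:smooth}. \qed

\end{document}
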